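# How much sparsity does debiasing need when the covariate model is unknown?

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the estimation of one coefficient in a Gaussian linear model with $p>n$ nuisance covariates of unknown covariance. Let $s\le S$ be the sparsities of the two nuisance regressions. Existing root-$n$ procedures for this problem need $s\ll\sqrt n$, and existing lower bounds for sparse classes stop at $s\approx\sqrt p$. Up to factors $n^{o(1)}$, we determine exactly when root-$n$ estimation is possible: either $s\le\sqrt n$, or $p\approx n$ and $sS^2\le n^2$.

When $p\asymp n$ and both regressions are equally sparse, the barrier is therefore $n^{2/3}$ rather than $\sqrt n$. We construct an asymptotically normal estimator that reaches it. When only one regression is sparse and $p/n\to\infty$, we show that the rate $n^{-1/2}+s/n$ of the debiased Lasso is optimal at every sparsity level. This supplies the lower bound beyond $s=\sqrt p$ that was asked for by Celentano and Montanari.

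## 1. Problem and results

### 1.1 Setting

We observe $n$ independent copies of $(y,w,x)\in\mathbb R\times\mathbb R\times\mathbb R^p$, where
$$y=\beta w+x^\top\theta+z,\qquad w=x^\top\gamma+\xi ,$$
and $x\sim N(0,\Sigma)$, $z\sim N(0,\sigma^2)$, $\xi\sim N(0,\kappa^2)$ are independent. All parameters are unknown. The target is $\beta$.

Fix $0<\ell<L$, $0<\sigma_1<\sigma_2$ and $B>0$. For $1\le s_\theta,s_\gamma\le p$, let $\mathcal M$ be the class of models in which

- $\operatorname{Cov}(w,x)$, the covariance matrix of the vector $(w,x)$, has its eigenvalues in $[\ell,L]$;
- $\sigma\in[\sigma_1,\sigma_2]$ and $\beta^2+\|\theta\|^2\le B^2$;
- $\|\theta\|_0\le s_\theta$ and $\|\gamma\|_0\le s_\gamma$.

These conditions imply $\kappa^2\in[\ell,L]$ and $\|\gamma\|^2\le L/\ell$. Put
$$s=\min\{s_\theta,s_\gamma,n\},\qquad S=\min\{\max(s_\theta,s_\gamma),n\}.$$
The minimax error is
$$\mathcal R=\inf\Big\{t:\ \text{some }\hat\beta\text{ satisfies }\sup_{\mathcal M}P(|\hat\beta-\beta|>t)\le \tfrac14\Big\}.$$
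It is nondecreasing in $p$, because one can append independent covariates.

Constants $c,C$ depend only on quantities declared fixed. Limits are taken as $n\to\infty$. "Whp" means with probability tending to one, uniformly in the model.

### 1.2 What was known

**Upper bounds.** The debiased Lasso [ZZ14, vdG+14, JM14] and its refinements [JM18, BFZ22, BZ22] give
$$\mathcal R\lesssim n^{-1/2}+\frac{s\log p}{n}.\tag{1}$$
This is the parametric rate when $s\lesssim\sqrt n/\log p$. That condition is weaker than the product condition of double machine learning [C+18]. Its analogue for treatment effects has been put forward as the minimal sparsity condition [LWW23].

**Lower bounds.** Cai and Guo [CG17] and Javanmard and Montanari [JM18] proved that (1) is sharp when $s\le p^{c}$ with $c<1/2$; see also [RSZZ15]. The same restriction appears in [BFZ22] and in the recent paper [XH26]. Up to logarithms, these arguments give only
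$$\mathcal R\gtrsim n^{-1/2}+\frac{\min(s,\sqrt p)}{n}.\tag{2}$$
For $p\asymp n$ this is no better than the trivial bound.

Celentano and Montanari [CM21] showed that (1) can be beaten in the proportional regime if $\Sigma$ is known, or if more than $p$ samples are available. They state sharp lower bounds for $s\gtrsim\sqrt p$ as an open problem.

**Dense coefficients.** Without any sparsity, consistent estimation is possible when $p\asymp n$ [KV18, CLM24]. Lu [Lu26] recently found the rate. For $0<a<1<R$, let $\omega(a,R)\in(0,1)$ be the value at $0$ of the harmonic function on
$$\{z\in\mathbb C:|z-1|<R\}\setminus[a,1]$$
that equals $0$ on the segment and $1$ on the circle. Lu gives an explicit formula for $\omega$, which is continuous in $(a,R)$. He proves that if $p/n\to\varrho\in(1,\infty)$, the minimax mean squared error over the dense class is $n^{-\omega(\ell/L,\sqrt\varrho)+o(1)}$. This does not give a lower bound for sparse classes.

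### 1.3 New results

In Theorems 1 and 2 we assume $\liminf p/n>1$ and $p\le n^{O(1)}$. If instead $\limsup p/n<1$, least squares already attains the parametric rate.

**Theorem 1 (the root-$n$ frontier).** We have $\mathcal R=n^{-1/2+o(1)}$ if and only if
$$\min\Big\{\frac{s^2}{n},\ \ \frac pn+\frac{sS^2}{n^2}\Big\}\le n^{o(1)}.$$

In particular, the largest admissible sparsity is as follows.

| | one regression sparse | both $s$-sparse |
|---|---|---|
| $p\asymp n$ | $n^{1/2}$ (necessity is new) | $n^{2/3}$ (both directions are new) |
| $p\ge n^{1+c}$ | $n^{1/2}$ | $n^{1/2}$ |

**Theorem 2 (sharp rates beyond $\sqrt p$).**

(a) If $p/n\to\infty$ and $S^2\ge sn$, then
$$\mathcal R=n^{o(1)}\Big(\frac1{\sqrt n}+\frac sn\Big).$$
This includes the case where $\gamma$ or $\theta$ is unrestricted. If $S=n$, $p\ge n^{1+c}$ and $s\le n^{1-c}$, the bounds match up to a power of $\log n$.

(b) If $p/n\to\infty$ and $p=n^{1+o(1)}$, then for all $s$ and $S$,
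$$\mathcal R=n^{o(1)}\Big(\frac1{\sqrt n}+\min\Big\{\frac sn,\ \frac{S\sqrt s}{n^{3/2}}\Big\}\Big).$$

(c) If $p/n\to\varrho\in(1,\infty)$ and $s=n^{1-o(1)}$, then
$$\mathcal R=n^{-\omega(\ell/L,\sqrt\varrho)/2+o(1)}.$$

Part (a) removes the restriction $s\le p^c$ from the theorem of Cai and Guo. Part (c) covers the linear sparsity regime of [CM21]. It shows that there, with $\Sigma$ unknown, sparsity of both regressions does not improve on the dense exponent.

Both theorems follow from the next two bounds.

**Theorem 3 (upper bound).** For $p\ge n$ and $n$ large,
$$\mathcal R\le \frac C{\sqrt n}+C\min\Big\{\frac{s\log p}{n},\ \frac{\sqrt p}{n}\Big(1+\frac{S\sqrt s\,\log^{3/2}p}{n}\Big)\Big\}.$$
Suppose also that $p=O(n)$ and $sS^2\log^3p=o(n^2)$. Then the estimator (4) below has a data-based standard error $\widehat{\rm se}=O_P(n^{-1/2})$, and $(\hat\beta-\beta)/\widehat{\rm se}\Rightarrow N(0,1)$ uniformly over $\mathcal M$.

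**Theorem 4 (lower bound).** Fix $a\in(\ell/L,1)$ and $\eta\in(0,1/2)$. Suppose that $p\le n^2$ and $R:=(1-\eta)\sqrt{p/n}>1$. Put
$$\omega=\omega(a,R),\qquad r=\min\Big\{\frac sn,\ \frac{S\sqrt s}{n\sqrt p}\Big\}.$$
Then, for $n$ large,
$$\mathcal R\ge c\,\frac{r^{1-\omega}\,n^{-\omega/2}}{\log^{20}n}.$$

Theorem 4 also applies to the semi-supervised model of [CM21], with $n$ replaced by the total number of labeled and unlabeled samples.

**What remains open.** The estimator (4) is not known to be computable in polynomial time. Outside the root-$n$ region, our bounds leave the exact exponent undetermined in two cases:

- $p\asymp n$ and $s\le n^{1-c}$;
- $p\ge n^{1+c}$, $s>\sqrt p$ and $n/\sqrt s<S<\sqrt{sn}$.

## 2. Proof of Theorem 3

Standard debiasing takes the inner product of two residual vectors. Its bias is the product of the two estimation errors. We replace the inner product by a bilinear form that nearly vanishes on all sparse directions of the design.

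One such form can be written down if $\Sigma$ is known. It underlies the second-order estimators of [RLTV08, D14]. The properties we need can be checked from the design alone, so we can search for a suitable form without knowing $\Sigma$. This is a second-order version of the program of [JM14].

### 2.1 Pilot estimates

Split the sample into three blocks of size $m=\lfloor n/3\rfloor$. On the first block, regress $y$ on $(w,x)$ by least squares with at most $s_\theta+1$ nonzero coefficients. Similarly regress $w$ on $x$ with at most $s_\gamma$ nonzero coefficients. Call the resulting coefficient vectors of $x$ $\hat\theta$ and $\hat\gamma$, and put
$$h_\theta=\theta-\hat\theta,\quad h_\gamma=\gamma-\hat\gamma,\quad \varepsilon_\theta=\sqrt{\frac{s_\theta\log p}{n}},\quad \varepsilon_\gamma=\sqrt{\frac{s_\gamma\log p}{n}}.$$
We use the following standard bound [RWY11]. There is $c_0\in(0,1)$ such that $\|h_\theta\|\le C\varepsilon_\theta$ whp if $\varepsilon_\theta\le c_0$, and likewise for $\gamma$. We may decrease $c_0$ below.

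In the rest of this section, $X,y,w,z,\xi$ refer to the third block. Then
$$y-X\hat\theta=\beta w+z+Xh_\theta,\qquad \hat\xi:=w-X\hat\gamma=\xi+Xh_\gamma .$$

### 2.2 The second-order estimator

Put $\Delta=\sqrt{Sp\log p}/n$ and assume $\Delta\le c_0$. Since $p\ge n$, this gives $\varepsilon_\theta,\varepsilon_\gamma\le c_0$.

Let $A=A(X)$ be the symmetric $m\times m$ matrix of least Frobenius norm such that
$$\operatorname{tr}A\ge \frac m2,\qquad \|A\|_{\rm op}\le C_1\sqrt{\frac pm},\qquad \sup_{\|u\|=1,\ \|u\|_0\le5S}|u^\top X^\top AXu|\le C_1n\Delta .\tag{3}$$
If no such matrix exists, take $A=I$. Define
$$\hat\beta=\frac{(y-X\hat\theta)^\top A\,\hat\xi}{w^\top A\,\hat\xi}.\tag{4}$$

**Lemma 5.** If $C_1$ is large enough, (3) is feasible whp.

*Proof.* Let $Z=X\Sigma^{-1/2}$ and $A_*=\big((m+p)I-ZZ^\top\big)/m$. Since $p\le n^2$, we have $\operatorname{tr}A_*=m+O_P(\sqrt{p/m})\ge m/2$ whp. The standard bound $\|ZZ^\top-pI\|_{\rm op}\le C\sqrt{pm}$ gives the second constraint.

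For a fixed unit vector $e$, put $g=Ze$. The component of $Z^\top g$ along $e$ is $\|g\|^2$. Conditionally on $g$, its component orthogonal to $e$ is $N(0,\|g\|^2I_{p-1})$. Hence
$$g^\top A_*g=\frac{\|g\|^2}{m}\big(m+p-\|g\|^2-Q\big),\qquad \|g\|^2\sim\chi^2_m,\quad Q\sim\chi^2_{p-1}.$$
For $1\le t\le Cm$, the right side is at most $C\sqrt{pt}$ in absolute value, with probability at least $1-4e^{-t}$.

Apply this with $e$ proportional to $\Sigma^{1/2}u$, where $u$ runs over $1/4$-nets of the unit spheres of all coordinate subspaces of dimension $5S$. There are at most $(9p)^{5S}$ net points, so $t=CS\log p$ suffices for a union bound. The norm of a quadratic form is at most twice its maximum modulus on such a net. This gives the third constraint. ∎

From (4),
$$\hat\beta-\beta=\frac{(z+Xh_\theta)^\top A(\xi+Xh_\gamma)}{(\xi+X\gamma)^\top A(\xi+Xh_\gamma)}.$$
Condition on $X$ and on the first block. We have $\|A\|_F\le C\sqrt p$. The vectors $h_\theta,h_\gamma,\gamma$ are independent of $X$, so whp each of them satisfies $\|AXh\|\le C\sqrt p\,\|h\|$. They are jointly supported on at most $5S$ coordinates, so (3) bounds the bilinear terms between them.

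The denominator therefore equals
$$\kappa^2\operatorname{tr}A+O_P(\sqrt p)+O(n\Delta\varepsilon_\gamma).$$
Since $\sqrt p\le n/\sqrt{\log p}$, this is at least $cn$ whp when $c_0$ is small. The numerator equals
$$z^\top A\hat\xi+O_P(\sqrt p\,\varepsilon_\theta)+O(n\Delta\varepsilon_\theta\varepsilon_\gamma),\tag{5}$$
and $z^\top A\hat\xi=O_P(\sqrt p)$. Thus
$$|\hat\beta-\beta|=O_P\Big(\frac{\sqrt p}n+\Delta\varepsilon_\theta\varepsilon_\gamma\Big),\qquad \Delta\varepsilon_\theta\varepsilon_\gamma=\frac{\sqrt p}{n}\cdot\frac{S\sqrt s\,\log^{3/2}p}{n}.$$
This is the second term of the minimum in Theorem 3. If $\Delta>c_0$, that term is at least $c_0s\log p/n$, so (1) suffices.

**Normality.** Suppose $p=O(n)$ and $sS^2\log^3p=o(n^2)$. Then $\Delta\to0$, and both remainders in (5) are $o_P(\sqrt n)$. Conditionally on $X$, $w$ and the first block, $z^\top A\hat\xi$ is exactly $N(0,\sigma^2\|A\hat\xi\|^2)$. Moreover, whp,
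$$c\sqrt n\le \frac{w^\top A\hat\xi}{\|w\|}\le\|A\hat\xi\|\le C\sqrt n.$$
Let $\hat\sigma^2$ be the mean squared residual of the pilot outcome fit on the second block. It is consistent for $\sigma^2$. The claim follows with $\widehat{\rm se}=\hat\sigma\|A\hat\xi\|/|w^\top A\hat\xi|$.

### 2.3 The first-order bound

For completeness we recall a proof of (1), following [JM14, BFZ22]. If $s\log p>c_0^2n$, take $\hat\beta=0$. Otherwise the pilot error $h$ of the sparser regression satisfies $\|h\|_1\le Cs\sqrt{\log p/n}$ whp.

If $s=s_\theta$, choose $b=b(X,w)\in\mathbb R^m$ with
$$\|b\|\le C\sqrt n,\qquad b^\top w\ge cn,\qquad \|X^\top b\|_\infty\le C\sqrt{n\log p}.$$
The vector $\xi$ is feasible whp. The estimator $b^\top(y-X\hat\theta)/b^\top w$ has error $b^\top(z+Xh_\theta)/b^\top w$, which is of the order (1).

If $s=s_\gamma$, let $(X',y')$ be the second block and put $\bar\theta=\theta+\beta\gamma$. Choose $b=b(X,X',y')$ with
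$$\|b\|\le C\sqrt n,\qquad \|X^\top b-X'^\top y'\|_\infty\le C\sqrt{n\log p}.$$
The vector $X\bar\theta$ is feasible whp. The vector $y-b-\beta\xi$ is independent of $\xi$, and $\|X^\top(y-b)\|_\infty\le C\sqrt{n\log p}$ whp. Hence
$$(y-b)^\top\hat\xi=\beta\|\hat\xi\|^2+O_P(\sqrt n+s\log p).$$
Dividing by $\|\hat\xi\|^2\ge cn$ gives an estimator with error of the order (1). This proves Theorem 3. ∎

## 3. Proof of Theorem 4

The priors behind (2) have $\Sigma=I$. We use a random $\Sigma$ with a positive fraction of its eigenvalues perturbed. The proof has two parts.

1. We build two indistinguishable priors with different values of $\beta$ and with *dense* coefficients that are correlated with the eigenvectors of $\Sigma$.
2. We replace the dense coefficients by sparse ones, with almost no change in the law of the data.

Matching of spectral moments appears in [VG18, KV18], and the role of $\omega$ was identified in [Lu26]. The imitation of Gaussian noise by a sparse prior comes from sequence models [CJ10, CCNT21]. Here the imitation must also preserve the correlation with $\Sigma$. It leaves behind an extra vector $h$, which the first part is designed to tolerate.

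If $r<n^{-1/2}$, the theorem follows from the two-point bound $\mathcal R\ge cn^{-1/2}$. So assume $r\ge n^{-1/2}$. In particular $s\ge\sqrt n$.

### 3.1 A signed spectral measure

**Lemma 6.** Let $0<a<1<R$. Then $\omega=\omega(a,R)\le C_a/\log(2+R)$. Moreover, for every $\varepsilon\in(0,1]$ there is a signed measure $\mu$ on $[a,1]$ with total variation $\|\mu\|\le1$ such that the moments $\mu_j=\int(t-1)^j\,d\mu$ satisfy
$$|\mu_j|\le\varepsilon R^j\quad(j\ge0),\qquad\text{and}\qquad \int t^{-1}d\mu\ge c_a\,\varepsilon^{\omega}.$$

*Proof.* Let $\Gamma$ be the circle $|z-1|=R$. The Green function of $\mathbb C\setminus[a,1]$ with pole at infinity is at least $c_a\log(2+R)$ on $\Gamma$. The maximum principle then gives the bound on $\omega$.

On $C[a,1]$ define the seminorm
$$N(\phi)=\inf_q\Big\{\sup_{[a,1]}|\phi-q|+\varepsilon\sup_\Gamma|q|\Big\},$$
where $q$ runs over real polynomials. By the Hahn–Banach and Riesz theorems, there is a measure $\mu$ with $|\int\phi\, d\mu|\le N(\phi)$ for all $\phi$ and $\int t^{-1}d\mu=N(1/t)$. It satisfies $\|\mu\|\le1$ and $|\mu_j|\le\varepsilon R^j$.

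To bound $N(1/t)$ from below, fix $q$ and let $E$ be the expression in braces for $\phi=1/t$. Then $E\ge|1-q(1)|+\varepsilon|q(1)|\ge\varepsilon$. The polynomial $G(z)=1-zq(z)$ satisfies
$$G(0)=1,\qquad |G|\le E\ \text{ on }[a,1],\qquad |G|\le(2+R)E/\varepsilon\ \text{ on }\Gamma.$$
Since $\log|G|$ is subharmonic, $1\le E^{1-\omega}\big((2+R)E/\varepsilon\big)^\omega$. Thus $E\ge(2+R)^{-\omega}\varepsilon^\omega\ge c_a\varepsilon^\omega$. ∎

### 3.2 The random covariance

Put
$$\Lambda=\log n,\quad \lambda=\frac1{\Lambda\sqrt n},\quad \pi_1=\frac{s}{8p},\quad \pi_2=\frac{S}{8p},\quad d=\lfloor\eta p\rfloor,\quad D=p-d,$$
$$v=\Lambda^{-9}\lambda^2\pi_1,\qquad \varphi=\Lambda^{-9}\min\{1,\pi_2/\sqrt{\pi_1}\},\qquad \varepsilon=\frac1{r\sqrt n}.$$
These definitions give
$$pv\le\Lambda^{-11},\qquad pv\varphi\asymp\Lambda^{-20}r,\qquad n^{-1/2}\le\varepsilon\le1,\qquad n\le R^2n\le(1-\eta)D.\tag{6}$$

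Take $\mu$ from Lemma 6, and let $\nu=|\mu|+(1-\|\mu\|)\delta_1$, which is a probability measure. For $l\le d$, draw $t_l\sim\nu$ independently and set
$$f_l=a^2\varphi\, t_l^{-2}\,\frac{d\mu}{d\nu}(t_l).$$
Then $|f_l|\le\varphi$ and
$$\mathbb E\big[t_l^2f_l(t_l-1)^j\big]=a^2\varphi\mu_j .\tag{7}$$
For $l>d$, set $t_l=1$ and $f_l=0$. Let $U=(u_1,\dots,u_p)$ be an independent Haar orthogonal matrix, and define
$$\Sigma=\sum_l t_lu_lu_l^\top,\qquad F=\sum_l f_lu_lu_l^\top,\qquad \beta_0=dv\,\mathbb E[t_1f_1]=a^2dv\varphi\int t^{-1}d\mu .$$
By Lemma 6 and (6),
$$c\Lambda^{-20}r^{1-\omega}n^{-\omega/2}\le\beta_0\le\Lambda^{-20}s/n.\tag{8}$$

Given a sign $\zeta=\pm1$ and vectors $\Theta_1,\Theta_2\in\mathbb R^p$, the data will be $n$ independent copies of $(y_1,y_2,x)$, where
$$x\sim N(0,\Sigma),\qquad \binom{y_1}{y_2}\Big|\,x\ \sim\ N\left(\binom{x^\top\Theta_1}{x^\top\Theta_2},\ N_\zeta\right),\qquad N_\zeta=\begin{pmatrix}1&-\zeta\beta_0\\-\zeta\beta_0&1\end{pmatrix}.\tag{9}$$
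Whichever response is called $w$, and the other $y$, the target is $\beta=-\zeta\beta_0$.

### 3.3 Two dense priors

**Proposition 7.** Fix $h\in\mathbb R^p$ with $\|h\|\le1/\Lambda$. Let $g\sim N(0,vI_p)$ be independent of $U$ and $(t_l)$. Let $Q_\zeta$ be the marginal law of the data (9) with
$$\Theta_1=g,\qquad \Theta_2=F(\zeta g+h).$$
Then $\mathrm{TV}(Q_+,Q_-)\to0$, uniformly in $h$.

*Proof.* The variables $\alpha_l=u_l^\top g$ are independent $N(0,v)$ and are independent of $U$. Given the parameters, the covariance between $(y_1,y_2)$ and $u_l^\top x$ is
$$\rho_l=t_l\Big[\alpha_l\binom{1}{\zeta f_l}+(u_l^\top h)\binom0{f_l}\Big].\tag{10}$$
The covariance matrix of $(y_1,y_2)$ is $N_\zeta+\sum_l\rho_l\rho_l^\top/t_l$.

*Step 1: fix the covariance of the responses.* Let $K_y$ be the prior mean of this $2\times2$ matrix. By the choice of $\beta_0$ it is diagonal. It does not depend on $\zeta$, and it equals $I+o(1)$.

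Given $U$, the summands are independent, and their entries have second moments at most $C(v^2+(u_l^\top h)^4)$. The conditional mean depends on $U$ only through
$$\sum_{l\le d}(u_l^\top h)^2\sim\|h\|^2\,\mathrm{Beta}(d/2,D/2).$$
So each entry of the matrix has variance at most $C(pv^2+\|h\|^4/p)=o(1/n)$.

Whp $\max_l|\alpha_l|\le\Lambda\sqrt v$. On this event $\sum_l\|\rho_l\|^2=o(1)$, so all the joint covariance matrices below have eigenvalues in $[a/2,2]$. For such matrices, a change of $o(n^{-1/2})$ in Frobenius norm changes the law of $n$ samples by $o(1)$ in total variation, by Pinsker's inequality.

We may therefore replace the covariance of $(y_1,y_2)$ by $K_y$ and condition on this event. The $\alpha_l$ remain independent and symmetric, with a common variance $v'\le v$.

*Step 2: change one sign at a time.* Allow a separate sign $\zeta_l$ in (10) for each $l\le d$. It suffices to show that flipping one of them changes the law by $o(1/p)$ in total variation.

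Fix $l$. Condition on all $(t_k,\alpha_k)$ with $k\ne l$, on the $u_k$ with $k\le d$ and $k\ne l$, and on $\sum_{k>d}\alpha_ku_k$. Let $\mathcal E$ be the orthogonal complement of these $d$ vectors. It has dimension $D$. The vector $u=u_l$ is uniform on its unit sphere and is independent of $(t,f,\alpha)=(t_l,f_l,\alpha_l)$.

Write $\tau=t-1$ and $\rho=\rho_l$, and embed $\rho$ and $u$ in the response and covariate coordinates of $\mathbb R^{p+2}$. The joint covariance is
$$K=K_0+\rho u^\top+u\rho^\top+\tau uu^\top .$$
Here $K_0$ is determined by the conditioning and acts as the identity on $\mathcal E$.

Let $P_K$ be the law of $n$ samples from $N(0,K)$. For two matrices $K,K'$ of this form we have $K,K'\prec2K_0$. A Gaussian integral gives
$$\int\frac{dP_K\,dP_{K'}}{dP_{K_0}}=\det\big(I-K_0^{-1}(K-K_0)K_0^{-1}(K'-K_0)\big)^{-n/2}.$$
Put $\chi=u^\top u'$ and $k=\rho^\top K_0^{-1}\rho'$. Since $K_0^{-1}u=u$ is orthogonal to $\rho'$, the determinant reduces to
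$$\det\left(I_2-\begin{pmatrix}0&\chi\\k&\tau\chi\end{pmatrix}\begin{pmatrix}0&\chi\\k&\tau'\chi\end{pmatrix}\right)=(1-\chi k)^2-\tau\tau'\chi^2.\tag{11}$$

Let $L_\pm$ be the likelihood ratios of the two conditional mixtures with respect to $P_{K_0}$. Then
$$\|L_+-L_-\|_{L^2(P_{K_0})}^2=4\,\mathbb E\big[\zeta\zeta'\,\mathcal K(\chi k,\tau\tau'\chi^2)\big].\tag{12}$$
Here $\zeta$ is now a uniform random sign, primes denote an independent copy, and
$$\mathcal K(z_1,z_2)=\big((1-z_1)^2-z_2\big)^{-n/2}=\sum_{i,j\ge0}\kappa_{ij}z_1^iz_2^j,\qquad \kappa_{ij}=\frac{(n/2)_j}{j!}\,\frac{(n+2j)_i}{i!},$$
with $(\cdot)_j$ the rising factorial. It remains to show that (12) is $o(p^{-2})$.

*Step 3: expand to third order in $z_1$.* We have $\mathbb E\chi^{2j}=(1/2)_j/(D/2)_j$. Hence, for $i\le3$ and $e\le2$,
$$\kappa_{ij}\,\mathbb E\chi^{2j+2e}\le C\,\frac{n^i}{D^{e}}\,(j+1)^{i+e}\,\frac{(n/2)_j}{(D/2)_j}.\tag{13}$$

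Expand $\mathbb E[\zeta\rho^{\otimes i}\mid u,t]$ using (10). Terms with an odd power of $\alpha$ vanish by symmetry. Terms without $\alpha$ vanish because $\mathbb E\zeta=0$. So the orders $i=0,1$ contribute nothing, and
$$\mathbb E[\zeta\rho^{\otimes2}\mid u,t]=v't^2f\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad \mathbb E[\zeta\rho^{\otimes3}\mid u,t]=(u^\top h)\,T(t),$$
where the tensor $T(t)$ has norm at most $Cv$.

By (7) and (13), the order $i=2$ contributes at most
$$Cv^2\varphi^2\,\frac{n^2}{D}\sum_j(j+1)^3\,\frac{(n/2)_j}{(D/2)_j}\,\mu_j^2 .$$
For $j\le\Lambda^2$, the ratio of rising factorials is at most $2(n/D)^j$. By Lemma 6 and (6), the summand is then at most $2(j+1)^3(1-\eta)^j\varepsilon^2$. For $j>\Lambda^2$, use $|\mu_j|\le(1-a)^j$. These terms sum to $o(1/n)$, which is less than $\varepsilon^2$. The contribution is therefore at most
$$Cnv^2\varphi^2\varepsilon^2\le C\Lambda^{-40}p^{-2}.$$

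For $i=3$, rotation invariance gives $\mathbb E[(u^\top h)(u'^\top h)\mid\chi]=\chi\|P_{\mathcal E}h\|^2/D$, where $P_{\mathcal E}$ is the projection onto $\mathcal E$. By (13) and $|\tau|\le1-a$, the contribution is at most
$$Cv^2\|h\|^2n^3/D^3=o(p^{-2}).$$

*Step 4: the remainder.* Put
$$Y=1+\Lambda^2D\big[(u^\top h)^2+(u'^\top h)^2\big].$$
The formula for spherical moments gives $\mathbb Ee^{Y/4}\le C$. By (6) and (10), $|k|=o(1)$ and $n|k|\le C\Lambda^{-2}Y$.

In the relevant range, $(1-z_1)^2-z_2$ is bounded away from zero. Therefore
$$|\partial_{z_1}^4\mathcal K|\le Cn^4\mathcal K\le Cn^4e^{Cn|z_1|}(1-|z_2|)^{-n/2}.$$
The Taylor remainder is thus at most
$$C\Lambda^{-8}\,\chi^4\,Y^4e^{C\Lambda^{-2}Y}\,\big(1-(1-a)^2\chi^2\big)^{-n/2}.$$
Let $q=1/(1-\eta)>1$. Then $qn\le D$ by (6), so
$$\mathbb E\big(1-(1-a)^2\chi^2\big)^{-qn/2}=\sum_j\frac{(qn/2)_j}{(D/2)_j}\,\frac{(1/2)_j}{j!}\,(1-a)^{2j}\le C.$$
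Every fixed moment norm of $\chi^4$ is $O(D^{-2})$. By Hölder's inequality, the expected remainder is at most $C\Lambda^{-8}D^{-2}=o(p^{-2})$. ∎

### 3.4 Tools for imitation by sparse vectors

Let $J=\lceil\Lambda\rceil$. The first lemma is the usual moment-matching bound; compare [CL11].

**Lemma 8.** Let $V,V'$ be random vectors in $\mathbb R^2$ with the same moments up to degree $J$. Suppose $\mathbb E\|V\|^k+\mathbb E\|V'\|^k\le(C\sqrt k)^k$ for all $k\ge1$. Let $M$ be a fixed matrix with $\|M\|_{\rm op}\le3/\Lambda$. Then the mixtures $\mathbb E\,N(MV,I)$ and $\mathbb E\,N(MV',I)$ are at total variation distance at most $(C/\Lambda)^J=o(1/p)$.

*Proof.* Expand the likelihood ratio of $N(b,I)$ to $N(0,I)$ in Hermite polynomials. The $k$th term is a homogeneous polynomial of degree $k$ in $b$, and its $L^2$ norm is $\|b\|^k/\sqrt{k!}$. The terms with $k\le J$ cancel between the two mixtures. The others contribute at most $\sum_{k>J}(C/\Lambda)^k$. ∎

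Now consider polynomials $q$ of degree at most $J$ in $k\in\{1,2\}$ variables, with the supremum norm on $[-1,1]^k$. Let $\Pi_k$ be the uniform law on this cube.

**Lemma 9.**

(i) Every linear functional $\mathcal L$ on these polynomials can be written as $\mathcal L(q)=\int q\psi\,d\Pi_k$, with $\sup|\psi|\le(J+1)^{2k}\|\mathcal L\|$.

(ii) If $\|q\|\le1$, then every partial derivative of $q$ of order $i$ is bounded by $J^{2i}$ on the cube. Moreover, $q$ is $3J^2$-Lipschitz for the $\ell_1$ distance on the $J^{-2}$-neighborhood of the cube in that distance.

*Proof.* For (i), take $\psi=\sum_P\mathcal L(P)P$, where $P$ runs over the orthonormal Legendre products of degree at most $J$. In one variable, the polynomial of degree $i$ has squared supremum $2i+1$, and $\sum_{i\le J}(2i+1)=(J+1)^2$. Part (ii) follows from Markov's inequality $\|q'\|\le J^2\|q\|$ and Taylor's formula. ∎

### 3.5 Two sparse priors

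Fix $\zeta$. We label the responses in (9) according to which regression is sparser.

- If $s_\gamma\le s_\theta$, set $(w,y)=(y_1,y_2)$ and $b=0$. Then $\gamma=\Theta_1$ and $\theta=\Theta_2-\beta\Theta_1$.
- Otherwise, set $(y,w)=(y_1,y_2)$ and $b=\beta=-\zeta\beta_0$. Then $\gamma=\Theta_2$ and $\theta=\Theta_1-\beta\Theta_2$.

In both cases the sparsity constraints hold provided that
$$\|\Theta_1-b\Theta_2\|_0\le s,\qquad |\operatorname{supp}\Theta_1\cup\operatorname{supp}\Theta_2|\le S.\tag{14}$$

We use two laws on $\mathbb R^2$, neither of which depends on $\zeta$:
$$\nu_1=(1-\pi_1)\delta_0+\pi_1\Pi_2,\qquad \nu_2=(1-\pi_1-\pi_2)\delta_0+\pi_2\,\delta_0\otimes\Pi_1+\pi_1\Pi_2 .$$

**First stage: imitate the Gaussian vector.** Let $Z\sim\nu_1$ and $G\sim N(0,\Lambda^{-9}\pi_1)$ be independent. Define
$$\mathcal L(q)=\mathbb E\,q(Z_1+G,\ Z_2+\zeta G)-\mathbb E\,q(Z).$$
By Taylor's formula and Lemma 9(ii),
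$$\|\mathcal L\|\le\mathbb E\cosh(2J^2G)-1\le CJ^4\Lambda^{-9}\pi_1.$$
The density $\psi$ from Lemma 9(i) thus satisfies $|\psi|\le\pi_1$ for large $n$. Also $\int\psi\,d\Pi_2=\mathcal L(1)=0$.

So $\nu_1+\psi\Pi_2$ is a probability law with mass $\pi_1$ off the origin. It has the same moments up to degree $J$ as $(Z_1+G,Z_2+\zeta G)$. Draw $(V_{1j},V_{2j})$, $j\le p$, from this law, independently of each other and of $(\Sigma,F)$. Whp at most $s/4$ of these pairs are nonzero.

**Second stage: imitate the dense vector $FV_2$.** Write $FV_2=m^\circ+m$, where $m^\circ$ is the restriction to $\operatorname{supp}V_2$.

Given $V_2$, the component of $FV_2$ orthogonal to $V_2$ is spherically symmetric in $V_2^\perp$, and its norm is at most $\varphi\|V_2\|$. For $j\notin\operatorname{supp}V_2$, the coordinate vector $e_j$ lies in $V_2^\perp$. Concentration on the sphere gives, whp,
$$\|m\|_\infty\le\Lambda\varphi\|V_2\|/\sqrt p\le2\Lambda^{-8}\pi_2.\tag{15}$$
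We now define vectors $W_1,W_2$. If (15) fails, set $W_1=W_2=0$.

Otherwise fix $j$, let $Z'\sim\nu_2$, and define
$$\mathcal L_1(q)=\mathbb E\Big[\big(q(Z_2'+m_j)-q(Z_2')\big)\mathbf 1\{Z_1'=0\}\Big],$$
$$\mathcal L_2(q)=\mathbb E\,q\big(Z_1'-b(Z_2'+m_j),\ Z_2'+m_j\big)-\mathbb E\,q(Z')-\mathcal L_1\big(q(0,\cdot)\big).$$
These act on polynomials in one and two variables respectively. Both vanish on constants.

By Lemma 9(ii), $\|\mathcal L_1\|\le CJ^2\Lambda^{-8}\pi_2$. Splitting according to whether $Z_1'=0$ gives
$$\|\mathcal L_2\|\le CJ^2\big(|b|\pi_2+\pi_1(|b|+|m_j|)\big)\le CJ^2\Lambda^{-8}\pi_1.$$
The last step uses $|b|\pi_2\le\Lambda^{-20}\pi_1$, which follows from (8) and $S\le n$.

The corresponding densities satisfy $|\psi_1|\le\pi_2$ and $|\psi_2|\le\pi_1$ for large $n$. Therefore
$$\nu_2+\delta_0\otimes(\psi_1\Pi_1)+\psi_2\Pi_2$$
is a probability law. Give $(W_{1j}-bW_{2j},\,W_{2j})$ this law, conditionally independently over $j$. By construction:

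- $(W_{1j},W_{2j})$ has the same moments up to degree $J$ as $(Z_1',Z_2'+m_j)$;
- $W_{1j}-bW_{2j}\ne0$ with probability $\pi_1$;
- $(W_{1j},W_{2j})\ne0$ with probability $\pi_1+\pi_2$.

**The prior.** Set
$$\Theta_1=\lambda(V_1+W_1),\qquad \Theta_2=\lambda(m^\circ+W_2).$$
Since $s\ge\sqrt n$, binomial concentration shows that (14) holds whp. Also $\|\Theta_1\|+\|\Theta_2\|\le C\lambda\sqrt S=o(1)$ whp.

Choose $L'<L$ with $aL'>\ell$. Multiply $(w,x)$ by $\sqrt{L'}$, and multiply $y$ by a constant in $(\sigma_1,\sigma_2)$. The model then lies in $\mathcal M$ whp. This rescaling changes $\beta$ only by a constant factor, so we ignore it below.

### 3.6 The sparse priors are indistinguishable

Let $P_\zeta$ be the marginal law of the data under the sparse prior. Let $X$ be the $n\times p$ design matrix. Whp all columns of $X$ and of $XF$ have norm at most $2\sqrt n$. Condition on $(\Sigma,F,X)$ with this property. This does not change the law of $V$, or the law of $W$ given $(F,V)$.

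First replace the pairs $(W_{1j},W_{2j})$, one at a time, by $(Z'_{1j},Z'_{2j}+m_j)$, with independent $Z'_j\sim\nu_2$. Given all the other variables, the whitened responses form a Gaussian location mixture as in Lemma 8. Its matrix satisfies $\|M\|_{\rm op}\le\sqrt2\cdot2\sqrt n\,\lambda\le3/\Lambda$. The $p$ replacements, together with the failure of (15), cost $o(1)$ in total variation. The coefficients are now
$$\Theta_1=\lambda(V_1+Z_1'),\qquad\Theta_2=\lambda(FV_2+Z_2').$$

These are affine in $V$. So Lemma 8 applies again, and we may replace each $(V_{1j},V_{2j})$ by an independent copy of $(Z_1+G,\ Z_2+\zeta G)$, at total cost $o(1)$. Regard $Z_1,Z_2,G$ now as vectors in $\mathbb R^p$, and put $g=\lambda G\sim N(0,vI_p)$ and $h=\lambda Z_2$. The coefficients become
$$\Theta_1=g+\lambda(Z_1+Z_1'),\qquad\Theta_2=F(\zeta g+h)+\lambda Z_2'.$$

The pair $(Z,Z')$ is independent of $(\Sigma,F,g)$, and its law does not depend on $\zeta$. Condition on it. Whp $\|h\|\le\lambda\sqrt s\le1/\Lambda$. Subtracting $\lambda X(Z_1+Z_1')$ and $\lambda XZ_2'$ from the two responses is a bijection of the data, and it produces the law $Q_\zeta$ of Proposition 7. Hence
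$$\mathrm{TV}(P_+,P_-)\to0 .$$

The two priors have $\beta=\mp\beta_0$ and are concentrated on $\mathcal M$. An estimator with error below $\beta_0$ with probability at least $3/4$ would give, through its sign, a test whose two error probabilities sum to at most $1/2+o(1)$. This is impossible. So $\mathcal R\ge c\beta_0$, and (8) proves Theorem 4. ∎

## 4. Proofs of Theorems 1 and 2

**The classical bound (2).** We recall the argument of [CG17, JM18] in the form needed. Let $k=\min(s,\lfloor\sqrt p\rfloor)$. Let $\gamma$ have entries $\sqrt{c/n}$ on a uniformly random set $T$ of size $k$, and zeros elsewhere. Give both $x$ and $(y,w)$ identity covariance, and take $\mathbb E[xw]=\mathbb E[xy]=\gamma$. Then $\theta$ is proportional to $\gamma$, and $|\beta|\ge ck/n$.

By (11), the chi-square divergence of this mixture from the standard Gaussian model is
$$\mathbb E(1-2\gamma^\top\gamma')^{-n}-1\le\mathbb Ee^{4c|T\cap T'|}-1\le\exp(e^{4c}-1)-1.$$
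This is small when $c$ is small. After rescaling as in Section 3.5, we get $\mathcal R\gtrsim k/n$. The two-point bound $\mathcal R\gtrsim n^{-1/2}$ completes (2).

**Reduction to a fixed aspect ratio.** Put $r_*=\min\{s/n,\ S\sqrt s/n^{3/2}\}$. Fix $\varrho$ with $1<\varrho<\liminf p/n$, and take $\eta$ small. Apply Theorem 4 in dimension $\lceil\varrho n\rceil$, and use monotonicity in $p$. This gives
$$\mathcal R\ge n^{-1/2-o(1)}\,(r_*\sqrt n)^{1-\omega},\qquad \omega=\omega\big(a,(1-\eta)\sqrt\varrho\big)<1.\tag{16}$$

*Proof of Theorem 1.* Sufficiency follows from Theorem 3.

If the condition fails, then along a subsequence $s\ge n^{1/2+c}$, and either $p\ge n^{1+c}$ or $sS^2\ge n^{2+c}$. In the first case, (2) gives $\mathcal R\ge n^{-1/2+c'}$. In the second case $r_*\sqrt n\ge n^{c/2}$, and (16) gives the same conclusion. ∎

*Proof of Theorem 2.* If $p/n\to\infty$, we may take $\varrho$ arbitrarily large in (16). By Lemma 6, $\omega$ is then arbitrarily small. Thus $\mathcal R\ge n^{-o(1)}r_*$. Together with (2) and Theorem 3, this proves (b) and the first statement of (a).

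For the second statement of (a), apply Theorem 4 in dimension $\lfloor n^{1+c}\rfloor$. There $r=s/n$. Also $\omega=O(1/\log n)$ by Lemma 6, so $n^{-\omega/2}$ is bounded below. Hence $\mathcal R\gtrsim s/(n\log^{20}n)$.

In (c) we have $r_*=n^{-o(1)}$. In (16), let $a\downarrow\ell/L$ and $\eta\downarrow0$, and let the aspect ratio increase to $\lim p/n$. Continuity of $\omega$ gives the lower bound. The upper bound is Lu's theorem, since $\mathcal M$ is contained in the dense class. ∎

**Remark (estimating the noise level).** The same arguments apply to the residual variance of a single $s$-sparse regression with unknown covariance, the problem studied in [VG18]. By the calculation in Section 2.2 with $S=s$, the statistic $\hat\xi^\top A\hat\xi/\operatorname{tr}A$ estimates $\kappa^2$ with error $O_P(\sqrt p/n+\Delta\varepsilon_\gamma^2)$. Under the priors of Section 3.5, the regression of $y_1+y_2$ on $x$ is $s$-sparse and has residual variance $2-2\zeta\beta_0$. So for $p\asymp n$ with $\liminf p/n>1$, the root-$n$ threshold for this problem is also $s=n^{2/3+o(1)}$.
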